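# MAXIMUM LIKELIHOOD ESTIMATION WITH FIXED-SEED PARTICLE FILTERS

Claude

*Autonomous unpublished manuscript*

We analyze the estimator that maximizes the likelihood approximation of a bootstrap particle filter whose random numbers are held fixed. Although resampling makes this criterion discontinuous, it is shown to converge uniformly in the parameter. With $n$ observations and $N$ particles, the estimator differs from the maximum likelihood estimator by an asymptotically normal error of exact order $(nN\log n)^{-1/4}$, and the threshold for efficiency is $N\asymp n/\log n$. The results concern uniformly mixing state-space models and are applied to a latent logistic autoregression.

*Key words and phrases.* Common random numbers, extreme values, simulated likelihood, state-space model.

**1. Introduction.** Let $y_1,\dots,y_n$ be observations from the state-space model

$$X_t=F_\theta(X_{t-1},\varepsilon_t),\qquad Y_t\mid X_t\sim g_\theta(X_t,\cdot),\qquad 1\le t\le n,\tag{1}$$

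where $X_0=x_0$ is given, the $\varepsilon_t$ are i.i.d. copies of $\varepsilon$ and $\theta\in\Theta\subset\mathbb R^p$ is unknown. The log-likelihood $\ell_n(\theta)$ is usually intractable. The bootstrap particle filter [6] approximates it from independent *seeds* $U_t^i\sim\mathrm{Uniform}(0,1)$ and $\varepsilon_t^i\sim\varepsilon$, $1\le i\le N$. Starting from $X_0^i=x_0$ and $W_0^j=j/N$, put

$$\begin{aligned}a_t(u)&=\min\{j:u\le W_{t-1}^j\},& X_t^i&=F_\theta\big(X_{t-1}^{a_t(U_t^i)},\varepsilon_t^i\big),\\ G_t^i&=g_\theta(X_t^i,y_t),& W_t^j&=\sum_{i\le j}G_t^i\Big/\sum_{i\le N}G_t^i,\end{aligned}\tag{2}$$

and

$$\tilde\ell_n(\theta)=\sum_{t=1}^n\log\Big(\frac1N\sum_{i=1}^NG_t^i\Big).\tag{3}$$

The same seeds are used for every $\theta$. We estimate $\theta$ by any $\tilde\theta_n$ with $\tilde\ell_n(\tilde\theta_n)\ge\sup_\Theta\tilde\ell_n-1/N$. See [5] for the use of particle likelihoods in macroeconomics and [8] for a survey.

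Let $\hat\theta_n$ maximize $\ell_n$. Much is known about $\tilde\ell_n(\theta)-\ell_n(\theta)$ at a single $\theta$; see [1, 3]. However, the indices $a_t(U_t^i)$ jump as $\theta$ varies, and one jump can alter the whole future of the filter. This is a recognized obstacle to using fixed seeds ([8], Section 5.1.1). The classical theory of simulation estimators [12] rests on stochastic equicontinuity and does not cover it. Hürzeler and Künsch [7] and, for scalar states, Malik and Pitt [10] modified the algorithm to restore continuity. The closest work is that of Olsson and Rydén [11]. For compact state spaces they ran filters on a finite grid, interpolated, and gave sufficient conditions on the grid and on $N$ for consistency and asymptotic normality. We know of no earlier rate or limit law for the maximizer of (3) itself.

Here we prove a uniform bound for $\tilde\ell_n-\ell_n$, which makes $\tilde\theta_n$ consistent however slowly $N$ grows. We then find the limit distribution of $\tilde\theta_n-\hat\theta_n$. The array of ancestor indices is piecewise constant in $\theta$ (cf. [14]). We show that its cells have diameter of order $n^{-1}N^{-3/2}$. After a common term is removed, the high values of the error on different cells behave like those of independent normal variables.

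Three ideas used below have precedents. Conditioning one step back, so that a discontinuous sum splits into a martingale and a smooth predictable part, is the device applied to $M$-processes by Wu [16]. The loss of coupling between filters with common seeds is discussed in [15]. That a parabola plus independent noise of Gumbel type has an approximately normal maximizer is known in statistical physics ([2], Section 4.1).

The results are stated in Section 2, applied in Section 3 and proved in Section 4.

**2. Main results.** The set $\Theta$ and the state space $\mathsf X\subset\mathbb R^d$ are compact and convex. Except in Corollary 2, the data are fixed and $\mathbb P$ refers to the seeds. Positive constants $c,C$ may change between occurrences and do not depend on $n$, $N$ or the data. Lebesgue measure and the Euclidean norm are both written $|\cdot|$. With $G=g_\theta(F_\theta(x,\varepsilon),y)$ and $G'=g_{\theta'}(F_{\theta'}(x',\varepsilon),y)$, define

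$$Q_y(s;\theta,x,\theta',x')=\sup_{z\in\mathbb R,\ 0\le\beta\le1}\mathbb P\big(|\beta G-(1-\beta)G'-z|<s\big).\tag{4}$$

This is symmetric in $(\theta,x)$ and $(\theta',x')$, and it bounds $\mathbb P(|G-bG'-z|<s)$ for all $b\ge0$. We use the following conditions.

(A1) $F_\theta(x,\varepsilon)$ has a density $f_\theta(x,\cdot)$ with respect to a probability measure $\nu$, which is uniformly Lipschitz in $(\theta,x)$. For some $c_0>0$, both $f_\theta$ and $g_\theta$ take values in $[c_0,1/c_0]$.

(A2) $F_\theta(x,e)$ and $g_\theta(x,y)$ have uniformly bounded first and second derivatives in $(\theta,x)$, and $\|\partial F_\theta/\partial x\|\le\rho<1$.

(A3) There are an interior point $\theta_0$ and a positive definite $J$ such that $\limsup_n n^{-1}\sup_{|\theta-\theta_0|\ge\epsilon}[\ell_n(\theta)-\ell_n(\theta_0)]<0$ for all $\epsilon>0$, $\ell_n\in\mathcal C^2$ near $\theta_0$, and $-n^{-1}\nabla^2\ell_n(\theta_n)\to J$ whenever $\theta_n\to\theta_0$.

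(A4) There are $c_1>0$ and $\alpha\in(0,1]$ such that, for all values of the arguments,

$$\mathbb E\,Q_y\big(c_1|\theta-\theta'|;\theta,F_\theta(x,\varepsilon),\theta',F_{\theta'}(x',\varepsilon)\big)\le1-c_1,\tag{5}$$

$$\int Q_y(s;\theta,x,\theta',x')\,\nu(dx)\le Cs^\alpha.\tag{6}$$

Condition (A1) is the usual strong mixing condition of particle filter theory. Condition (A2) keeps a simulated path stable under changes of $\theta$. Condition (A3) concerns only the exact likelihood. For correctly specified, identifiable, smooth stationary models satisfying (A1), with nonsingular Fisher information $J$, it holds almost surely and $\sqrt n(\hat\theta_n-\theta_0)\Rightarrow\mathcal N(0,J^{-1})$; see [4]. By (5) the parameter affects the weights within two steps, and by (6) different parents give different weights. Some such condition is needed in Theorem 2, since $\tilde\ell_n=\ell_n$ when $g_\theta$ does not depend on the state.

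2.1. *Uniform approximation.* Theorem 1 shows that uniformity in $\theta$ costs only a logarithm.

THEOREM 1. *Assume* (A1) *and* (A2). *For all $n,N\ge2$ and $z\ge0$,*

$$\mathbb P\Big[\sup_{\theta\in\Theta}|\tilde\ell_n(\theta)-\ell_n(\theta)|>C\Big(\frac nN+\sqrt{\frac{n(z+\log nN)}N}\Big)\Big]\le e^{-z}.\tag{7}$$

COROLLARY 1. *Assume* (A1)–(A3) *and $N=N_n\to\infty$. Then $\tilde\theta_n\to\theta_0$ in probability, and*

$$|\tilde\theta_n-\hat\theta_n|=O_{\mathbb P}\big[N^{-1/2}+(nN)^{-1/4}(\log nN)^{1/4}\big].\tag{8}$$

2.2. *Asymptotic normality.* With $p_\theta$ denoting densities under (1), let

$$h_{t,\theta}(x)=p_\theta(y_t,\dots,y_n\mid X_t=x)/p_\theta(y_t,\dots,y_n\mid y_1,\dots,y_{t-1}).$$

Let $\pi_{t,\theta}$ be the law of $X_t$ given $y_1,\dots,y_t$. At $\theta=\hat\theta_n$ put $k_t(x,e)=h_{t,\theta}(F_\theta(x,e))$, $\bar k_t(e)=\int k_t(x,e)\pi_{t-1,\theta}(dx)$ and

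$$\varphi_t=k_t-\bar k_t,\qquad\sigma_{t,n}^2=\int\mathbb E\varphi_t^2(x,\varepsilon)\,\pi_{t-1,\theta}(dx),\qquad\sigma_n^2=\frac1n\sum_{t=1}^n\sigma_{t,n}^2.\tag{9}$$

Thus $\sigma_n^2$ is the part of the Monte Carlo variance that the shared innovations do not explain. By Lemma 3, $c\le\sigma_n\le C$ for large $n$.

THEOREM 2. *Assume* (A1)–(A4) *and $n^{b_1}\le N\le n^{b_2}$, where $1/2<b_1\le b_2<\infty$. Then*

$$\sigma_n^{-1/2}\Big[\frac p2\,nN\log(n^3N^5)\Big]^{1/4}(\tilde\theta_n-\hat\theta_n)\Rightarrow\mathcal N(0,J^{-1}).\tag{10}$$

COROLLARY 2. *Let the data be stationary, ergodic and independent of the seeds. Assume that the conditions of Theorem 2 hold almost surely with nonrandom $\theta_0,J$, and that $\sqrt n(\hat\theta_n-\theta_0)\Rightarrow\mathcal N(0,J^{-1})$. Then $\sigma_n$ converges almost surely to a constant $\sigma>0$. If $N\log n/n\to\varrho\in(0,\infty]$, then*

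$$\sqrt n(\tilde\theta_n-\theta_0)\Rightarrow\mathcal N\Big(0,\Big(1+\frac\sigma{2\sqrt{p\varrho}}\Big)J^{-1}\Big).\tag{11}$$

*If $N\log n/n\to0$, then $\sqrt n|\tilde\theta_n-\theta_0|\to\infty$ in probability. Hence, in this range of $N$, $\tilde\theta_n$ is efficient if and only if $N\log n/n\to\infty$.*

REMARK 1. The bound (8) gives efficiency when $N/(n\log n)\to\infty$. In the true threshold the logarithm is in the denominator, because $\tilde\theta_n$ is determined by the gaps between the highest errors, and these gaps shrink as the number of cells grows.

REMARK 2. The theorems concern the global maximizer under multinomial resampling, implemented as in (2). Other resampling schemes and noncompact state spaces are not treated.

**3. An application.** Let $\mathsf X=[0,1]$, let $\varepsilon_t$ be uniform on $(0,1)$, and consider the binary time series

$$\operatorname{logit}X_t=\theta_1+\theta_2X_{t-1}+\operatorname{logit}\varepsilon_t,\qquad\mathbb P(Y_t=1\mid X_t)=\varpi+(1-2\varpi)X_t,$$

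where $\varpi\in(0,1/2)$ is a known misclassification rate.

PROPOSITION 1. *If $\Theta\subset\mathbb R\times(0,4)$ is compact and convex, then* (A1), (A2) *and* (A4) *hold, with $\alpha=1/2$.*

PROOF. With $m=\theta_1+\theta_2x$ and $\mu=\exp(-m)$, we have $F_\theta(x,u)=F^m(u):=u/[u+\mu(1-u)]$. The transition density at $x'$ is $\mu/[1+(\mu-1)x']^2$, and $|\partial F_\theta/\partial x|\le\theta_2/4$. This gives (A1) and (A2).

A linear combination $\psi$ of $1,F^m,F^{m'}$ is a quadratic polynomial divided by a function bounded above and below. By Remez's inequality,

$$\mathbb P(|\psi(\varepsilon)|<s)\le C(s/\|\psi\|_\infty)^{1/2}.\tag{12}$$

For $\psi=\beta F^m-(1-\beta)F^{m'}-z$, the values at $0,1/2,1$ show that $\|\psi\|_\infty\ge c|m-m'|$. Hence $Q_y\le C(s/|m-m'|)^{1/2}$, and (6) follows by integration.

In (5) the relevant difference of indices is $\theta_1-\theta_1'+\theta_2F^m(\varepsilon)-\theta_2'F^{m'}(\varepsilon)$. By its values at $\varepsilon=0,1$ and (12), its modulus exceeds $c|\theta-\theta'|$ with probability at least $1/2$. So the left side of (5) is at most $3/4$ for small $c_1$. □

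**4. Proofs.** Let $\mathcal F_t$ be generated by the seeds up to time $t$, and write $g_t=g_\theta(\cdot,y_t)$. Let $\eta_t$ be the law of $X_t$ given $y_1,\dots,y_{t-1}$. Let $\pi_t^N$ be the empirical measure of the $X_t^i$ with weights proportional to $G_t^i$. Given $\mathcal F_{t-1}$, the $X_t^i$ are i.i.d.; call their law $q_t^N$. Note that

$$h_t(x)=g_t(x)\int f_\theta(x,x')h_{t+1}(x')\,\nu(dx')\big/\eta_t(g_t),\qquad h_{n+1}=1.\tag{13}$$

4.1. *Proof of Theorem 1.* The first lemma is standard (cf. [3]).

LEMMA 1. (i) *We have $c\le h_{t,\theta}\le C$. The function $h_{t,\theta}(x)$ is $C$-Lipschitz in $(\theta,x)$, the laws $\eta_t,\pi_t$ are $C$-Lipschitz in $\theta$ in total variation, and $\ell_n$ is $Cn$-Lipschitz.*

(ii) *If $|\psi|\le1$, then $\mathbb P(|(\pi_t^N-\pi_t)\psi|+|(q_t^N-\eta_t)\psi|>z)\le Ce^{-cNz^2}$.*

PROOF. By (A1) and Birkhoff's theorem, each step of the filter recursion and of (13) contracts Hilbert's projective metric by a factor $\rho_1<1$. Changing $\theta$ to $\theta'$ perturbs each step by $O(|\theta-\theta'|)$. A geometric series, (13) and $\ell_n=\sum\log\eta_t(g_t)$ give (i).

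For (ii), telescope over the time $s\le t$ at which the exact recursion replaces the particle recursion. The $s$th term is bounded by $C\rho_1^{t-s}$ times a centered mean of $N$ bounded, conditionally i.i.d. variables. Apply Hoeffding's inequality and add the sub-Gaussian norms. □

Let $A(\theta)=(a_t(U_t^i))_{t,i}$ be the ancestor array. For $\mathbf a=(\mathbf a_t^i)\in\{1,\dots,N\}^{nN}$, the *frozen* system is (2) with $a_t(U_t^i)$ replaced by $\mathbf a_t^i$. Its quantities are marked $(\theta;\mathbf a)$, and they depend on the seeds only through $\boldsymbol\varepsilon=(\varepsilon_t^i)$. The symbol $\nabla$ always means differentiation with the array frozen. By (A2), the first two derivatives of $X_t^i$, $G_t^i$ and $W_t^j$ are bounded by $C$.

The event $A(\theta)=\mathbf a$ occurs exactly when every $U_t^i$ lies in $I_t^i(\theta;\mathbf a):=(W_{t-1}^{\mathbf a_t^i-1},W_{t-1}^{\mathbf a_t^i}](\theta;\mathbf a)$. Hence

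$$\mathbb P(A(\theta)=\mathbf a\mid\boldsymbol\varepsilon)=\prod_{t,i}|I_t^i(\theta;\mathbf a)|,\qquad|I_t^i|\ge c_0^2/N.\tag{14}$$

LEMMA 2. *Let $\psi(\theta;\mathbf a)$ be $\boldsymbol\varepsilon$-measurable and $D$-Lipschitz in $\theta$. For compact $\Theta'\subset\Theta$,*

$$\mathbb P\Big[\sup_{\Theta'}\psi(\theta;A(\theta))>z+\frac D{nN^2}\Big]\le C(nN^2)^p\sup_{\Theta'}\mathbb P[\psi(\theta;A(\theta))>z].$$

PROOF. Cover $\Theta'$ by $C(nN^2)^p$ balls of radius $1/(nN^2)$ centered in $\Theta'$. Consider the ball with center $\theta_1$. Given $\boldsymbol\varepsilon$, the array $\mathbf a$ occurs somewhere in it with probability at most

$$\prod_{t,i}\Big(|I_t^i(\theta_1;\mathbf a)|+\frac C{nN^2}\Big)\le\Big(1+\frac C{nN}\Big)^{nN}\mathbb P(A(\theta_1)=\mathbf a\mid\boldsymbol\varepsilon).$$

Sum over the arrays with $\psi(\theta_1;\mathbf a)>z$ and over the balls. □

PROOF OF THEOREM 1. By (13) and telescoping, as in [1],

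$$Z(\theta):=\tilde\ell_n(\theta)-\ell_n(\theta)=\sum_{t=1}^n\log(1+\Delta_t),\qquad\Delta_t=\frac1N\sum_{i=1}^N\Big[\frac{h_t(X_t^i)}{q_t^N(h_t)}-1\Big].\tag{15}$$

Since $c\le1+\Delta_t\le C$, we have $|Z|\le Cn$ and $|\log(1+\Delta_t)-\Delta_t|\le C\Delta_t^2$. The Hoeffding and Schwarz inequalities give $\mathbb E[(1+\Delta_t)^\lambda\mid\mathcal F_{t-1}]\le\exp[C(\lambda^2+|\lambda|)/N]$ for $|\lambda|\le cN$. Taking $\lambda=\pm(Nz/n)^{1/2}$ yields

$$\mathbb P\big[|Z(\theta)|>C(n/N+\sqrt{nz/N})\big]\le2e^{-z}.$$

If this $\lambda$ is not admissible, the bound follows from $|Z|\le Cn$. Now apply Lemma 2 to $|Z(\theta;\mathbf a)|$ with $D=Cn$. □

PROOF OF COROLLARY 1. We have $\ell_n(\hat\theta_n)-\ell_n(\tilde\theta_n)\le2\sup|Z|+1/N=o_{\mathbb P}(n)$. By (A3), $\tilde\theta_n$ is consistent, and the left side is at least $cn|\tilde\theta_n-\hat\theta_n|^2$ with probability tending to one. Then (7) gives (8). □

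4.2. *Linearization.* From now on the conditions of Theorem 2 hold and $n$ is large. Put

$$r=[N^{-1/2}+(nN)^{-1/4}]\log n,\qquad\delta=n^{-1}N^{-3/2},\qquad\kappa=\alpha/50,\qquad L=n^{\gamma_0}.$$

The constant $\gamma_0\in(0,1/4)$ is fixed in Lemma 8; $c$ and $C$ do not depend on it. Parameters range over $\mathcal W=\{|\theta-\hat\theta_n|\le r\}$, and $\gamma>0$ is a generic exponent.

An event holds *with overwhelming probability* (w.o.p.) if it fails with probability at most $\exp(-n^\gamma)$, uniformly in its indices. Polynomially many such events may be intersected. Write $\xi\prec b$ if, for each $\epsilon>0$, $|\xi|\le n^\epsilon b$ w.o.p. By truncation and Azuma's inequality, a sum of $m$ martingale differences that are each $\prec b$ is $\prec b\sqrt m$, provided $m$, $1/b$ and the differences are polynomially bounded.

Let $\zeta_t^i(\theta)$ be $\varphi_t(X_{t-1}^{a_t(U_t^i)},\varepsilon_t^i)/\sigma_n$ minus its conditional mean given $\mathcal F_{t-1}$. Define

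$$S(\theta)=(nN)^{-1/2}\sum_{t,i}\zeta_t^i(\theta),\qquad\Gamma_t(\theta,\theta')=\mathbb E[\zeta_t^1(\theta)\zeta_t^1(\theta')\mid\mathcal F_{t-1}],\qquad\Gamma=\frac1n\sum_t\Gamma_t.$$

LEMMA 3. (i) *$\sigma_{t,n}+\sigma_{t+1,n}\ge c$ for $2\le t<n$, and $\Gamma_t(\theta,\theta)-\sigma_{t,n}^2/\sigma_n^2\prec r$.*

(ii) *There is an $\boldsymbol\varepsilon$-measurable $R_n$, free of $\theta$, such that $\bar Z(\theta):=[Z(\theta)-R_n]/(\sigma_n\sqrt{n/N})$ satisfies $|\bar Z(\theta)-S(\theta)|\le n^{-\gamma}$ w.o.p.*

PROOF. (i) At $\hat\theta_n$ consider the seminorm given by $[\psi]^2=\mathbb E\operatorname{var}_{\pi_{t-1}}\psi(F(\cdot,\varepsilon))\le\eta_t(\psi^2)$. Then $\sigma_{t,n}=[h_t]$. Since $\pi_{t-1}\le C\nu$, (6) gives $[g_t]\ge c$. By (13),

$$h_t(x)=g_t(x)[1+\mathbb E\varphi_{t+1}(x,\varepsilon)]/\eta_t(g_t).$$

Jensen's inequality and $\eta_t\le C\pi_t$ now give $\sigma_{t,n}\ge c-C\sigma_{t+1,n}$. The assertion on $\Gamma_t$ follows from Lemma 1.

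(ii) By Lemma 1, $q_t^N(h_t)-1\prec N^{-1/2}$. Hence the $i$th summand of $\Delta_t$ equals $\bar k_t(\varepsilon_t^i)-1+\sigma_n\zeta_t^i$ plus a martingale difference that is $\prec r$. Also $\Delta_t\prec N^{-1/2}$ and $N\mathbb E(\Delta_t^2\mid\mathcal F_{t-1})-v_t\prec r$, where $v_t=\operatorname{var}_{\eta_t}(h_t)$ at $\hat\theta_n$. Take

$$R_n=N^{-1}\sum_{t,i}[\bar k_t(\varepsilon_t^i)-1]-\sum_tv_t/(2N).$$

Expanding (15) to second order gives $\bar Z-S\prec r+N^{-1/2}+r\sqrt{n/N}+\sqrt n/N$. This is polynomially small because $b_1>1/2$. □

For finite $H\subset\mathbb R^p$ let $\|H\|=\max_{v\in H}|v|$, and suppose $\|H\|\le L$. Let $B_t(\theta,H)$ be the union over $j<N$ of the intervals spanned by the points $W_{t-1}^j(\theta+\delta v;A(\theta))$, $v\in H\cup\{0\}$. These intervals are disjoint and $\mathcal F_{t-1}$-measurable. Almost surely, the runs at $\theta$ and at all $\theta+\delta v$, $v\in H$, have the same ancestors up to time $t$ if and only if $U_s^i\notin B_s(\theta,H)$ for all $s\le t$ and all $i$. Put also

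$$V(\theta;\mathbf a)=N\delta\sum_{t,i}\big(|\nabla W_{t-1}^{\mathbf a_t^i-1}|+|\nabla W_{t-1}^{\mathbf a_t^i}|\big)(\theta;\mathbf a).$$

LEMMA 4. (i) *$\nabla W_t^j\prec N^{-1/2}$, and $V(\theta;A(\theta))\le C$ w.o.p.*

(ii) *There are nonrandom $\mu_t(H)\in[0,C\|H\|]$, free of $\theta$, with $\mu_t(\{v\})\ge c|v|$ for $t\ge3$, such that for each fixed $\epsilon>0$ and every time interval $\mathcal T$, w.o.p.*

$$\Big|N\sum_{t\in\mathcal T}|B_t(\theta,H)|-\frac1n\sum_{t\in\mathcal T}\mu_t(H)\Big|\le\epsilon\|H\|.\tag{16}$$

PROOF. Condition on $\mathcal F_{t-1}$ and set $\xi^i=\nabla G_t^i-G_t^i\,\mathbb E\nabla G_t^1/\mathbb EG_t^1$. These vectors are i.i.d., bounded and centered, and

$$\nabla W_t^j=\Big(\sum_{i\le j}\xi^i-W_t^j\sum_{i\le N}\xi^i\Big)\Big/\sum_{i\le N}G_t^i.$$

So $|\nabla W_t^j|$ is $\prec N^{-1/2}$ and has conditional mean at most $CN^{-1/2}$. The contribution of time $t$ to $V$ is therefore $\prec1/n$, with mean at most $C/n$ given $\mathcal F_{t-2}$. Azuma's inequality along even and odd times proves (i).

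By the central limit theorem, the conditional law of $\sqrt N\nabla W_t^j$ is uniformly within $o(1)$, in Wasserstein distance, of $\mathcal N(0,\frac jN(1-\frac jN)\Sigma_t^N)$. Here $\Sigma_t^N=\operatorname{cov}(\xi^1)/(\mathbb EG_t^1)^2$. Define $\xi$ and $\Sigma_t$ in the same way for the exact model at $\hat\theta_n$, with $(\varepsilon_1,\dots,\varepsilon_t)$ drawn from its law given $y_1,\dots,y_{t-1}$.

Up to $O(\rho^m)$, the pair $(G_t^i,\nabla G_t^i)$ is a function of the ancestor at time $t-m$ and the $m$ later innovations of its lineage, and this function is Lipschitz in $\theta$. Use Lemma 1 at time $t-m$ and Hoeffding's inequality at the later steps, with $m$ large and fixed. It follows that $\|\Sigma_t^N-\Sigma_t\|\le\epsilon$ w.o.p. for each $\epsilon>0$.

Next, $\Sigma_t\ge c\,\mathrm{Id}$ for $t\ge2$. Indeed, let $|v|=1$ and let $G,G'$ be the weights of the same innovation path at $\hat\theta_n$ and $\hat\theta_n+sv$. Then $G'-bG=sv^\top\xi+O(s^2)$ for a constant $b=1+O(s)$. Given the earlier innovations, $(\varepsilon_{t-1},\varepsilon_t)$ has density at least $c_0^2$ with respect to its unconditional law. So (5) with $s\downarrow0$ yields $\mathbb P(|v^\top\xi|\ge c_1/2)\ge c_0^2c_1$.

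Finally, with $\operatorname{wid}_H(z)=\max_{v,v'\in H\cup\{0\}}z^\top(v-v')$, Taylor's formula gives

$$N|B_t(\theta,H)|=\frac1{nN}\sum_j\operatorname{wid}_H(\sqrt N\nabla W_{t-1}^j)+O\Big(\frac{\|H\|^2}{n^2N}\Big).$$

Azuma's inequality proves (16), with $\mu_1=0$ and $\mu_t(H)=(\pi/8)\int\operatorname{wid}_H\,d\mathcal N(0,\Sigma_{t-1})$. □

4.3. *Decoupling.* Consider the runs at $\theta$ and $\theta'$, the second marked by primes. Put

$$m_t=|\{u:a_t(u)\ne a_t'(u)\}|,\qquad O_t^j=(W_t^j-W_t'^j)\sum_iG_t^i.$$

Write $Q_t^{jk}(s)=Q_{y_t}(s;\theta,X_{t-1}^j,\theta',X_{t-1}'^k)$. Let $Q_t[s,u]$ be its value at $j=a_t(u)$, $k=a_t'(u)$.

LEMMA 5. *Let $2\le t<n$, and let $s,q\in(0,1]$ have polynomially bounded inverses.*

(i) *For $R\ge s$, on the event $\int_0^1Q_t[s,u]\,du\le1-q$ we have $\#\{j:|O_t^j|\le R\}\prec(R/s)\sqrt{N/q}$.*

(ii) *W.o.p., both $\int Q_t[s,u]\mathbf 1_{a_t(u)\ne a_t'(u)}\,du$ and $N^{-1}\sum_{|j-k|=1}Q_t^{jk}(s)$ are at most $Cs^\alpha+N^{-1/3}$.*

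(iii) *W.o.p., at most $N^{1-\gamma}$ pairs $j\ne k$ satisfy $|W_t^j-W_t'^k|\le N^{-3/2}$.*

(iv) *W.o.p., $|\Gamma_{t+1}(\theta,\theta')|\le n^{-\gamma}+CN^{-1}\#\{j:|O_t^j|\le N^{1/8}\}$.*

PROOF. We work with generation $t$, or $t-1$ in (ii), conditionally on the earlier ones. The pairs $(X^i,X'^i)$ are then i.i.d. Let $T_j,T_j'$ be the partial sums of their weights. For $b\in[c_0^2,c_0^{-2}]$ put $E_j=(T_{j-1},T_j]$ and $E_k'=(bT_{k-1}',bT_k']$.

At $b=T_N/T_N'$ we have $O^j=T_j-bT_j'$, and $|E_j\cap E_k'|/T_N$ is the measure of the set of $u$ that select the parents $(j,k)$. The endpoints are $CN$-Lipschitz in $b$. By a union bound over a polynomially fine net, it suffices to treat nonrandom $b$, with doubled thresholds.

(i) The increments of the walk $T_j-bT_j'$ put mass at most $1-q$ on any open interval of length $2s$. The Kolmogorov–Rogozin inequality [13] gives

$$\sup_z\mathbb P(|T_j-bT_j'-z|\le2R)\le C(R/s)(jq)^{-1/2}.$$

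From any starting point, the expected number of visits to $[-2R,2R]$ in $N$ steps is thus at most $K=C(R/s)\sqrt{N/q}$. By the Markov property, more than $l\lceil2K+1\rceil$ visits have probability at most $2^{-l}$.

(ii) An interval $E_k'$ with $k<j$ can meet $E_j$ only if it meets $[T_{j-1},T_{j-1}+1/c_0]$. There are at most $C$ such $k$, and they are determined by the first $j-1$ pairs. For each of them, (6) bounds the conditional mean of $Q_t^{jk}(s)$ by $Cs^\alpha$. Apply Azuma's inequality in $j$. The case $k>j$ is symmetric, and the second sum is handled in the same way.

(iii) Given the first $j-1$ pairs, at most $C$ of the points $bT_k'$, $k<j$, can lie within $s=CN^{-1/2}$ of $T_j$. By (6) with $\beta=1$ and Lemma 1, w.o.p. $\sup_z\mathbb P(|G_t^j-z|<2s\mid\mathcal F_{t-1})\le Cs^\alpha+N^{-1/3}$. Conclude as in (ii).

(iv) Write $\varphi=\varphi_{t+1}$, and let $\mathbb E_e$ integrate $e$ against the law of $\varepsilon$. The conditional means subtracted in $\zeta_{t+1}$ are $\prec r$ by Lemma 1. It remains to bound

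$$N^{-1}\sum_{j,k}\mathbb E_e[\varphi(X^j,e)\varphi(X'^k,e)]\,|E_j\cap E_k'|.$$

Divide the indices into blocks of length $D=\lfloor N^{1/10}\rfloor$, the last possibly shorter. A nonzero term with $j,k$ in one block has $|T_j-bT_j'|\le CD$. These terms produce the count in (iv).

By symmetry we need only consider terms with $k$ in an earlier block than $j$. A block of $m\le D$ indices $j$ contributes at most $CD$ to the sum. Given the earlier blocks, the mean of its contribution is bounded in modulus by $C\mathbb E_e\|\psi_e\|_1$, where

$$\psi_e(z)=\sum_{j\le m}\mathbb E[\varphi(X^j,e)\mathbf 1_{z\in E_j}].$$

Let $\mu_e=\mathbb E[G^1\varphi(X^1,e)]/\mathbb EG^1$. Since $\pi_t\varphi(\cdot,e)=0$ at $\hat\theta_n$, Lemma 1 and Fubini's theorem give $\mathbb E_e|\mu_e|\prec r$. Subtracting $\mu_e$ from $\varphi$ changes $\|\psi_e\|_1$ by at most $CD|\mu_e|$. After this centering, with $\chi(\omega)=\mathbb E\exp(\mathrm i\omega G^1)$,

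$$\hat\psi_e(\omega)=\frac{\mathbb E[\varphi(X^1,e)(\exp(\mathrm i\omega G^1)-1)]}{\mathrm i\omega}\cdot\frac{1-\chi(\omega)^m}{1-\chi(\omega)}.$$

Near zero the expectation is $O(\omega^2)$ and $|1-\chi|\ge c|\omega|$, so $|\hat\psi_e|\le C$ there. Elsewhere Schwarz's inequality gives $|\hat\psi_e|^2\le C\omega^{-2}\operatorname{Re}(1-\chi)^{-1}$. The function $\operatorname{Re}(1-\chi)^{-1}$ is positive and harmonic in the upper half-plane, so

$$\int_{\mathbb R}\frac{\operatorname{Re}(1-\chi(\omega))^{-1}}{1+\omega^2}\,d\omega\le\frac\pi{1-\chi(\mathrm i)}\le C.$$

Thus $\|\psi_e\|_2\le C$. As $\psi_e$ is supported in $[0,CD]$, we get $\|\psi_e\|_1\le C\sqrt D$. By Azuma's inequality over blocks, the terms from different blocks, divided by $N$, total $\prec D^{-1/2}+r+\sqrt{D/N}$. □

We need two further observations. Every $u$ between $W_t^j$ and $W_t'^j$ selects different parents in the two runs. Hence

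$$m_{t+1}\ge\sum_{j<N}\min\big(|W_t^j-W_t'^j|,\,c_0^2/(2N)\big).\tag{17}$$

Also, with $s_1=CN^{-\kappa}$, for every $i$,

$$\mathbb P\big(m_{t+1}<N^{-\kappa}\mid\text{all seeds up to time }t\text{ except }\varepsilon_t^i\big)\le2Q_t[s_1,U_t^i].\tag{18}$$

To see this, let $N/4\le j\le3N/4$. From $O^j=(T_jT_N'-T_NT_j')/T_N'$ we get $|O^j|\ge c|G^i-b_jG'^i-z_j|$, with $b_j>0$ and $z_j$ not involving particle $i$. If $m_{t+1}<N^{-\kappa}$, then (17) forces $|O^j|\le CN^{-\kappa}$ for at least half of these $j$. Markov's inequality gives (18).

LEMMA 6. *Let $\tau^*=\min\{t\ge2:m_t\ge N^{-\kappa}\}$.*

(i) *W.o.p., for all $\tau^*\le t<n$, we have $\#\{j:|O_t^j|\le N^{1/8}\}\le N^{3/4}$, $m_{t+1}\ge1/2$ and $|\Gamma_{t+1}(\theta,\theta')|\le n^{-\gamma}$.*

(ii) *If $|\theta-\theta'|\ge L\delta$, then w.o.p. $\tau^*\le nL^{-1/2}$, $|\Gamma(\theta,\theta')|\le n^{-\gamma}$ and $A(\theta)\ne A(\theta')$.*

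PROOF. (i) Suppose $m_t\ge N^{-\kappa}$ and take $s=N^{-2\kappa/\alpha}$. Lemma 5(ii) gives $\int Q_t[s,u]\,du\le1-m_t/2$. By Lemma 5(i), the count is $\prec N^{1/8+1/25+1/2+\kappa/2}$, hence at most $N^{3/4}$. Since $a_{t+1}(u)=a_{t+1}'(u)=j$ forces $|O_t^j|\le C$, we get $m_{t+1}\ge1-CN^{-1/4}$. Use induction and Lemma 5(iv).

(ii) Let $3\le t<\tau^*$ and $s=c_1L\delta$. The following $\mathcal F_{t-1}$-measurable statements hold w.o.p. By (5) and Hoeffding's inequality, $N^{-1}\sum_jQ_{t-1}^{jj}(s)\le1-c_1/2$. As $m_{t-1}<N^{-\kappa}$, it follows that $\int Q_{t-1}[s,u]\,du\le1-c$. Apply Lemma 5(i) with

$$R=s\sqrt N L^{-1/4}=c_1L^{3/4}/(nN),$$

together with (17) and Lemma 5(ii). All but $o(N)$ indices $j$ then satisfy

$$cR/N\le|W_{t-1}^j-W_{t-1}'^j|<c_0^2/(2N),\qquad Q_t^{j,j+1}(s_1)\vee Q_t^{j+1,j}(s_1)\le1/4.$$

For such $j$, the points between the two thresholds select the parents $(j,j+1)$ or $(j+1,j)$. Hence $|\{u:Q_t[s_1,u]\le1/4\}|\ge cR$.

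Some $U_t^i$ falls in this set with conditional probability at least $cL^{3/4}/n$. By (18), $\tau^*=t+1$ then follows with probability at least $1/2$. Therefore $\mathbb P(\tau^*>nL^{-1/2})\le\exp(-cL^{1/4})+\exp(-n^\gamma)$. The other assertions follow from (i). □

4.4. *Tail probabilities.* Let $\Psi$ be the standard normal tail function.

LEMMA 7. *Fix $k$ and $K$. Let $\theta_1,\dots,\theta_k$ be at least $L\delta$ apart, $1\le\lambda_l\le K\sqrt{\log n}$ and $\mathcal E=\{S(\theta_l)>\lambda_l,\ l\le k\}$. For $\mathcal F_{t-1}$-measurable sets $B_t\subset[0,1]$ put $\Lambda=N\sum_t|B_t|$ and $\mathcal K=\{U_t^i\notin B_t\text{ for all }t,i\}$. Let $0\le\Lambda_0\le\log^2n$ be nonrandom. If $\Lambda\ge\Lambda_0$ w.o.p., then uniformly*

$$\mathbb P(\mathcal E\cap\mathcal K)\le(1+o(1))e^{-\Lambda_0}\prod_l\Psi(\lambda_l).$$

*If $\Lambda\le\Lambda_0$ w.o.p., the reverse inequality holds. In particular, $\mathbb P(\mathcal E)\sim\prod_l\Psi(\lambda_l)$.*

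PROOF. Trim the sets once the running total reaches $\log^2n$. It then suffices to show that $\mathbb E(e^\Lambda\mathbf 1_{\mathcal E\cap\mathcal K})\sim\prod\Psi(\lambda_l)$ when $\Lambda\le\log^2n$ surely.

Regard $S$ and $\zeta_t^i$ as $k$-vectors and $\Gamma$ as a matrix. For $z\in\mathbb C^k$ with $|z|\le\log^4n$, let

$$\psi_t=\mathbb E\big[\exp(z^\top\zeta_t^1/\sqrt{nN})\mathbf 1_{U_t^1\notin B_t}\mid\mathcal F_{t-1}\big]=1-|B_t|+\frac{z^\top\Gamma_tz}{2nN}+O\Big(\frac{|z||B_t|}{\sqrt{nN}}+\frac{|z|^3}{(nN)^{3/2}}\Big).$$

By successive conditioning, the variable

$$M(z):=e^{z^\top S}\mathbf 1_{\mathcal K}\prod_t\psi_t^{-N}=\mathbf 1_{\mathcal K}\exp\big[z^\top S+\Lambda-z^\top\Gamma z/2+O(n^{-\gamma})\big]\tag{19}$$

has mean one. This step does not use the separation of the $\theta_l$.

By Lemmas 3 and 6, $\Gamma=\mathrm{Id}+O(n^{-\gamma})$ w.o.p. The exceptional event is negligible by Schwarz's inequality, since $\mathbb E|e^{z^\top S}|^2\le e^{C|z|^2}$. Thus $\Phi(z):=\mathbb E(e^{z^\top S+\Lambda}\mathbf 1_{\mathcal K})$ satisfies $|\Phi(z)-e^{z^\top z/2}|\le n^{-\gamma}[1+\Phi(\operatorname{Re}z)]$. Using this first for real $z$, we obtain

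$$|\Phi(z)-e^{z^\top z/2}|\le Cn^{-\gamma}e^{|\operatorname{Re}z|^2/2}.\tag{20}$$

Put $\varsigma=\log^{-2}n$ and $x_l=\lambda_l\pm1/\log n$. By Laplace inversion,

$$\mathbb E\Big[e^\Lambda\mathbf 1_{\mathcal K}\prod_l\Psi\Big(\frac{x_l-S(\theta_l)}\varsigma\Big)\Big]=\frac1{(2\pi\mathrm i)^k}\int_{\operatorname{Re}z=x}\Phi(z)e^{\varsigma^2z^\top z/2-z^\top x}\prod_l\frac{dz_l}{z_l}.$$

The range $|z|>\log^4n$ contributes $O(\exp(-c\log^4n))$. By (20), the right side is

$$\prod_l\Psi\big(x_l/\sqrt{1+\varsigma^2}\big)+O\big(n^{-\gamma}e^{-|x|^2/2}\log^{4k}n\big)\sim\prod_l\Psi(\lambda_l).$$

The two choices of sign bracket $\mathbb E(e^\Lambda\mathbf 1_{\mathcal E\cap\mathcal K})$ up to $O(\Psi(\log n))$, which is negligible. □

Define $\bar\lambda$, $w$ and $\lambda_*$ by

$$\bar\lambda^2=\frac p2\log(n^3N^5),\qquad w^2=\frac{\sigma_n}{\bar\lambda\sqrt{nN}},\qquad\Psi(\lambda_*)=(\delta/w)^p.$$

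Then $\lambda_*\sim\bar\lambda$, $L\delta=o(w)$ and $w=o(r)$. The left side of (10) is $(\tilde\theta_n-\hat\theta_n)/w$. For fixed $\iota\in(0,1]$ let $\mathcal G_\iota=(\hat\theta_n+\iota\delta\mathbb Z^p)\cap\mathcal W$. The next lemma shows that high values on distinct arrays do not cluster.

LEMMA 8. *Let $\theta_1,\dots,\theta_k\in\mathcal G_\iota$ be at least $2L\delta$ apart, and let $\mathcal E$ be as in Lemma 7 with all levels equal to $\lambda=\lambda_*+O(1/\lambda_*)$. Then uniformly*

$$\sum_{\theta'\in\mathcal G_\iota,\ |\theta'-\theta_1|\le L\delta}\mathbb P\big[\mathcal E,\ S(\theta')>\lambda,\ A(\theta')\ne A(\theta_1)\big]=o(\Psi(\lambda)^k).\tag{21}$$

PROOF. Write $\theta'=\theta_1+\delta v$, and let $\tau\le n$ be the first time at which the two arrays differ. Fix a large $R$ and a small $\epsilon_0$. Put $\epsilon=1/2$ if $|v|>R$ and $\epsilon=\epsilon_0$ otherwise. There are three cases.

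(a) *$\tau>(1-\epsilon)n$.* If $|v|>R$, the seeds avoid $B_t(\theta_1,\{v\})$ up to time $n/2$. Lemmas 4 and 7 bound the probability by $2\exp[-\min(c|v|,\log^2n)]\Psi(\lambda)^k$. If $|v|\le R$, some seed hits one of the last $\lceil\epsilon_0n\rceil$ sets. The lower bound in Lemma 7 then gives $(CR\epsilon_0+o(1))\Psi(\lambda)^k$.

(b) *$\tau\le(1-\epsilon)n$ and $\tau^*\le\tau+1$.* By Lemmas 3(i) and 6, the martingale $[S(\theta_1)+S(\theta')]/2+\sum_{l\ge2}S(\theta_l)$ has predictable variance at most $k-c\epsilon$ w.o.p. on this event. It also exceeds $k\lambda$. By (19) with empty $B_t$, the probability is at most

$$C\exp[-(k+c\epsilon)\lambda^2/2]\le n^{-c_2\epsilon}\Psi(\lambda)^k,$$

where $c_2>0$ does not depend on $k$, $\iota$ or $\gamma_0$.

(c) *$\tau<n$ and $\tau^*>\tau+1$.* Let $\tilde{\mathbb P}$ have density $M(\lambda,\dots,\lambda)$, with empty $B_t$. Under $\tilde{\mathbb P}$, given $\mathcal F_{t-1}$, the pairs $(U_t^i,\varepsilon_t^i)$ are i.i.d. with density in $[1/2,2]$ relative to their original law. On $\{\tau\ge t\}$, (18) therefore gives

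$$\tilde{\mathbb P}(\tau=t,\ m_{t+1}<N^{-\kappa}\mid\mathcal F_{t-1})\le CN\int_{B_t(\theta_1,\{v\})}Q_t[s_1,u]\,du.$$

Each interval of $B_t(\theta_1,\{v\})$ selects adjacent parents and has length $\prec L\delta N^{-1/2}$. By Lemma 5(ii), the right side is $\prec LN^{-\alpha\kappa}/n$ under $\mathbb P$. Discard the exceptional events under $\mathbb P$, together with the one for $\Gamma$. On what remains of $\mathcal E$ we have $M^{-1}\le2e^{-k\lambda^2/2}$. Summing over $t$, the probability is at most $Ln^{-\alpha\kappa/4}\Psi(\lambda)^k$.

Now fix $\gamma_0$ with $p\gamma_0<c_2/2$ and $(p+1)\gamma_0<\alpha\kappa/4$. The sum has $O(L^p)$ terms, and boundedly many have $|v|\le R$. So (b) and (c) contribute $o(\Psi(\lambda)^k)$. In (a), let $n\to\infty$, then $\epsilon_0\to0$, then $R\to\infty$. □

4.5. *Proof of Theorem 2.* Call $\theta\in\mathcal G_\iota$ a *leader* if it is the lexicographically first grid point with its ancestor array. Let $\Xi_n$ be the point process of the pairs

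$$\big((\theta-\hat\theta_n)/w,\ \lambda_*(S(\theta)-\lambda_*)\big),\qquad\theta\text{ a leader}.$$

The frozen $\bar Z$ is $C\sqrt{nN}$-Lipschitz. Hence

$$A(\theta)=A(\theta'),\quad|\theta-\theta'|\le2L\delta\quad\Longrightarrow\quad|\bar Z(\theta)-\bar Z(\theta')|\le n^{-\gamma}.\tag{22}$$

LEMMA 9. *Every subsequence has a further subsequence along which $\Xi_n$ converges, on $\mathbb R^p\times(-\infty,\infty]$, to a Poisson process with intensity $c_\iota e^{-z}\,dv\,dz$, for some $c_\iota>0$.*

PROOF. Take grid points $\theta_1,\dots,\theta_k$ within $O(w)$ of $\hat\theta_n$ and at least $L\delta$ apart, and levels $\lambda_l=\lambda_*+O(1/\lambda_*)$. Write $P_0=\prod\Psi(\lambda_l)$. Let $\mathcal R$ be the event that some $\theta_l$ shares its array with a grid point more than $R\delta$ away. By Lemmas 4, 6(ii) and 7,

$$\mathbb P(\mathcal E\cap\mathcal R)\le\Big(2k\sum_{v\in\iota\mathbb Z^p,\ |v|>R}e^{-c|v|}+o(1)\Big)P_0.\tag{23}$$

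Let $H_R$ consist of the lexicographically negative $v\in\iota\mathbb Z^p$ with $|v|\le R$. Outside $\mathcal R$, the point $\theta_l$ is a leader if and only if $A(\theta_l+\delta v)\ne A(\theta_l)$ for all $v\in H_R$.

For $H_1,\dots,H_k\subset H_R$ take $B_t=\bigcup_lB_t(\theta_l,H_l)$. Its intervals have length $\prec\delta N^{-1/2}$. By Lemmas 5(iii) and 6, after time $nL^{-1/2}+1$ only $O(N^{1-\gamma})$ of them meet an interval belonging to another $l$. Overlaps thus change $\Lambda$ by $\prec L^{-1/2}+N^{-\gamma}$. With $\bar\mu=n^{-1}\sum_t\mu_t$, Lemmas 4 and 7 give

$$\mathbb P(\mathcal E\cap\mathcal K)=\Big[\prod_le^{-\bar\mu(H_l)}+o(1)\Big]P_0.$$

Choose a subsequence along which $\sum_{H\subset H_R}(-1)^{\#H}e^{-\bar\mu(H)}$ has a limit $\vartheta_R$ for every integer $R$. By inclusion–exclusion with $k=1$, the $\vartheta_R$ are limiting conditional probabilities of decreasing events. So they decrease to some $\vartheta\ge0$. Inclusion–exclusion for general $k$ and (23) give, uniformly,

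$$\mathbb P(\mathcal E,\ \text{all }\theta_l\text{ are leaders})=(\vartheta^k+o(1))P_0.\tag{24}$$

To see that $\vartheta>0$, take $k=1$ and $R$ so large that (23) is at most $P_0/2$. On $\mathcal E\setminus\mathcal R$ there is a leader within $R\delta$ of $\theta_1$. By (22) and Lemma 3, its value of $S$ exceeds $\lambda_1-n^{-\gamma}$ w.o.p. Hence $\vartheta\,\#\{v\in\iota\mathbb Z^p:|v|\le R\}\ge1/2$.

Set $c_\iota=\vartheta\iota^{-p}$. Fix a relatively compact finite union of rectangles, of limiting intensity $\mu$, and consider the points of $\Xi_n$ in it. Distances below are between the corresponding leaders. Since $\Psi(\lambda_*+z/\lambda_*)\sim e^{-z}(\delta/w)^p$, (24) shows that the expected number of ordered $k$-tuples with all distances above $L\delta$ tends to $\mu^k$. Those with some distance below $2L\delta$ contribute $o(1)$.

Call a point isolated if no other lies within $L\delta$. Distinct leaders have distinct arrays, so by Lemma 8 the remaining tuples with a nonisolated member also contribute $o(1)$. The number of isolated points therefore has factorial moments tending to $\mu^k$, and it is asymptotically Poisson. By the case $k=1$, the expected number of nonisolated points tends to zero. Convergence of means and void probabilities on all such sets implies the assertion, by Kallenberg's criterion ([9], Appendix). □

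It remains to pass from the grid to the continuum.

LEMMA 10. *There is an event $\mathcal V$, holding w.o.p., with the following property. Let $\mathcal Q$ be a cube of side $\delta$ that meets $\{|\theta-\hat\theta_n|\le r/2\}$, let $3\mathcal Q$ be its concentric triple, and let $2\le\lambda\le K\sqrt{\log n}$. Then, with $C$ free of $\iota$,*

$$\mathbb P\big[\mathcal V,\ \sup\nolimits_{\mathcal Q}\bar Z>\lambda\big]\le C\Psi(\lambda),\tag{25}$$

$$\mathbb P\big[\mathcal V,\ \bar Z(\theta)>\lambda\text{ and }A(\theta)\notin A(\mathcal G_\iota\cap3\mathcal Q)\text{ for some }\theta\in\mathcal Q\big]\le C\iota\Psi(\lambda).\tag{26}$$

PROOF. The function $V(\cdot;\mathbf a)$ is $C\sqrt N$-Lipschitz. By Lemmas 2 and 4, $\mathcal V=\{\sup_{\mathcal W}V(\theta;A(\theta))\le C\}$ holds w.o.p. Let $\theta_1$ be the center of $\mathcal Q$ and condition on $\boldsymbol\varepsilon$. Only arrays with

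$$V(\theta_1;\mathbf a)\le C+1,\qquad\bar Z(\theta_1;\mathbf a)>\lambda-n^{-\gamma}$$

can contribute. Fix one. Write $I_t^i=I_t^i(\theta_1;\mathbf a)$, and let $e_t^i$ be $\delta\sqrt p$ times the Lipschitz constant on $3\mathcal Q$ of the endpoints of $I_t^i(\cdot;\mathbf a)$. Then $e_t^i=o(|I_t^i|)$. The bounds on $V$ and on second derivatives give $\sum e_t^i/|I_t^i|\le C$.

Let $\mathcal U\subset[0,1]^{nN}$ be the set of $(U_t^i)$ for which $\mathbf a$ occurs in $\mathcal Q$. By (14),

$$|\mathcal U|\le\prod_{t,i}(|I_t^i|+2e_t^i)\le C\,\mathbb P(A(\theta_1)=\mathbf a\mid\boldsymbol\varepsilon).$$

Summing over the arrays and using Lemmas 3 and 7 proves (25).

Now contract each coordinate toward the midpoint of $I_t^i$ by the factor $1-3\iota e_t^i/|I_t^i|$. A point of $I_t^i(\theta;\mathbf a)$, $\theta\in\mathcal Q$, is mapped into the same interval, at distance at least $\iota e_t^i$ from its endpoints. The image of $\mathcal U$ is therefore a subset of $\mathcal U$ on which $\mathbf a$ also occurs at the grid point nearest to $\theta$. The Jacobian is at least $1-C\iota$. So the part of $\mathcal U$ on which $\mathbf a$ misses $\mathcal G_\iota\cap3\mathcal Q$ has measure at most $C\iota|\mathcal U|$, and (26) follows. □

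PROOF OF THEOREM 2. Put $\tilde v=(\tilde\theta_n-\hat\theta_n)/w$. By (8), $|\tilde v|\le r/(2w)$ with probability tending to one. Up to $o(1)$, $\tilde v$ maximizes

$$\mathcal M_n(v)=\lambda_*[\bar Z(\hat\theta_n+wv)-\lambda_*]-d_n(v),\qquad d_n(v)=\frac{\lambda_*[\ell_n(\hat\theta_n)-\ell_n(\hat\theta_n+wv)]}{\sigma_n\sqrt{n/N}}.$$

By (A3) and the choice of $w$, $d_n(v)=(1/2+o(1))v^\top Jv$ uniformly for $|v|\le r/w$. We argue along subsequences. Fix $\epsilon>0$.

By Lemma 9 with $\iota=1$ and Lemma 3, there is $z_0$ such that $\mathcal M_n(\tilde v)>-z_0$ with probability at least $1-\epsilon-o(1)$.

Next cover the range $K<|v|\le r/(2w)$ by cubes of side $\delta$ in $\theta$. Apply (25) at the levels $\lambda_*+(c|v|^2-z_0)/\lambda_*$, capped at a large multiple of $\sqrt{\log n}$. There are polynomially many cubes, so the capped ones contribute $o(1)$. Since $\Psi(\lambda+s)\le e^{-\lambda s}\Psi(\lambda)$ for $s\ge0$, we get for large $K$

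$$\mathbb P\big[\mathcal M_n(v)>-z_0\text{ for some }K<|v|\le r/(2w)\big]\le Ce^{z_0}\int_{|v|>K-1}e^{-c|v|^2}dv+o(1).$$

Choose $K>1/\epsilon$ so that the first term is below $\epsilon$.

Now sum (26) over the cubes covering $|v|\le K$, at level $\lambda_*-z_0/\lambda_*$. The result is at most $C\iota K^pe^{z_0}$, which is below $\epsilon$ for small $\iota$. Hence, with probability at least $1-3\epsilon-o(1)$, we have $|\tilde v|\le K$ and $A(\tilde\theta_n)$ occurs at a grid point within $C\delta$ of $\tilde\theta_n$. By Lemma 6(ii), the leader of this array lies within $2L\delta$ of $\tilde\theta_n$.

By (22) and Lemma 3, this leader gives a point $(v,z)$ of $\Xi_n$ with $v=\tilde v+o(1)$. Up to $o(1)$, that point maximizes $z-v^\top Jv/2$ among all points with $|v|\le K+1$.

In the Poisson limit of Lemma 9, the map $(v,z)\mapsto(v,z-v^\top Jv/2)$ produces the intensity $c_\iota e^{-v^\top Jv/2}e^{-z}\,dv\,dz$. The highest point is therefore unique and has a positive gap to the next. Its location has density proportional to $e^{-v^\top Jv/2}$ on $|v|\le K+1$, whatever the value of $c_\iota$. Letting $\epsilon\to0$ gives $\tilde v\Rightarrow\mathcal N(0,J^{-1})$. □

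PROOF OF COROLLARY 2. Extend the data to a two-sided stationary sequence. By the contraction in Lemma 1, $\sigma_{t,n}^2$ differs by $O(|\hat\theta_n-\theta_0|+\rho_1^t+\rho_1^{n-t})$ from a fixed bounded function of the sequence shifted by $t$. The ergodic theorem and Lemma 3 give $\sigma_n\to\sigma>0$.

Since (10) holds for almost every data sequence, $\tilde v$ is asymptotically independent of $\sqrt n(\hat\theta_n-\theta_0)$. Moreover,

$$\sqrt n(\tilde\theta_n-\theta_0)=\sqrt n(\hat\theta_n-\theta_0)+\sqrt n\,w\,\tilde v,\qquad nw^2=\sigma_n\sqrt{n/N}\big/\bar\lambda.$$

We always have $\bar\lambda^2\asymp\log n$, and $\bar\lambda^2\sim4p\log n$ when $0<\varrho<\infty$. So $nw^2\to\sigma/(2\sqrt{p\varrho})$ whenever $N\log n/n\to\varrho\in[0,\infty]$. This proves the two limit statements, and the criterion for efficiency follows by passing to subsequences. □

## REFERENCES

[1] BÉRARD, J., DEL MORAL, P. and DOUCET, A. (2014). A lognormal central limit theorem for particle approximations of normalizing constants. *Electron. J. Probab.* **19** no. 94.

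[2] BOUCHAUD, J.-P. and MÉZARD, M. (1997). Universality classes for extreme-value statistics. *J. Phys. A* **30** 7997–8015.

[3] DEL MORAL, P. (2004). *Feynman–Kac Formulae*. Springer, New York.

[4] DOUC, R., MOULINES, É. and RYDÉN, T. (2004). Asymptotic properties of the maximum likelihood estimator in autoregressive models with Markov regime. *Ann. Statist.* **32** 2254–2304.

[5] FERNÁNDEZ-VILLAVERDE, J. and RUBIO-RAMÍREZ, J. F. (2007). Estimating macroeconomic models: A likelihood approach. *Rev. Econom. Stud.* **74** 1059–1087.

[6] GORDON, N. J., SALMOND, D. J. and SMITH, A. F. M. (1993). Novel approach to nonlinear/non-Gaussian Bayesian state estimation. *IEE Proc. F* **140** 107–113.

[7] HÜRZELER, M. and KÜNSCH, H. R. (2001). Approximating and maximising the likelihood for a general state-space model. In *Sequential Monte Carlo Methods in Practice* 159–175. Springer, New York.

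[8] KANTAS, N., DOUCET, A., SINGH, S. S., MACIEJOWSKI, J. and CHOPIN, N. (2015). On particle methods for parameter estimation in state-space models. *Statist. Sci.* **30** 328–351.

[9] LEADBETTER, M. R., LINDGREN, G. and ROOTZÉN, H. (1983). *Extremes and Related Properties of Random Sequences and Processes*. Springer, New York.

[10] MALIK, S. and PITT, M. K. (2011). Particle filters for continuous likelihood evaluation and maximisation. *J. Econometrics* **165** 190–209.

[11] OLSSON, J. and RYDÉN, T. (2008). Asymptotic properties of particle filter-based maximum likelihood estimators for state space models. *Stochastic Process. Appl.* **118** 649–680.

[12] PAKES, A. and POLLARD, D. (1989). Simulation and the asymptotics of optimization estimators. *Econometrica* **57** 1027–1057.

[13] PETROV, V. V. (1995). *Limit Theorems of Probability Theory*. Oxford Univ. Press.

[14] ROSATO, C., BERAUD, V., HORRIDGE, P., SCHÖN, T. B. and MASKELL, S. (2021). Efficient learning of the parameters of non-linear models using differentiable resampling in particle filters. arXiv:2111.01409.

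[15] SEN, D., THIERY, A. H. and JASRA, A. (2018). On coupling particle filter trajectories. *Stat. Comput.* **28** 461–475.

[16] WU, W. B. (2007). $M$-estimation of linear models with dependent errors. *Ann. Statist.* **35** 495–521.
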